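# Absolutely continuous spectrum of substitutions: an algebraic criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a primitive aperiodic substitution subshift or self-affine tiling system has an absolutely continuous spectral component if and only if its Fourier matrices satisfy a polynomial identity of Rudin–Shapiro type. We deduce that the spectrum is purely singular for all bijective substitutions in any dimension, all substitutions with irreducible characteristic polynomial, all two-letter substitutions, all self-similar interval exchanges, and all pseudo-Anosov translation flows. We also construct substitutions with a Lebesgue component and an irrational expansion factor.

## 1. Introduction

Throughout, $\zeta$ is a primitive aperiodic substitution on $d$ letters or prototiles. Its substitution matrix is $L$, where $L_{ab}$ counts the occurrences of $b$ in $\zeta(a)$. The Perron–Frobenius eigenvalue of $L$ is $\lambda$. We consider two kinds of uniquely ergodic systems.

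* **(W)** The subshift of a substitution on words.
* **(T)** The $\mathbb R^m$-action on the tiling space of a self-affine tile substitution with finite local complexity.

Class (T) contains the *self-similar flow* of a word substitution, whose tile lengths form a positive eigenvector of $L$. It also contains the unit suspensions of block substitutions on $\mathbb Z^m$, the $\mathbf q$-substitutions of [B]. A $\mathbb Z^m$-action has singular spectrum exactly when its unit suspension does.

### Previous results

For constant length, Queffélec [Q] and Bartlett [B] described the spectrum through correlation measures. Bartlett proved singularity for *commutative* bijective substitutions, extending [Q, BG], and suggested that all bijective substitutions may be singular. Berlinkov and Solomyak [BeS] showed that, for constant length, an absolutely continuous component requires an eigenvalue of $L$ of modulus $\sqrt\lambda$.

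For non-constant length, singularity follows if a certain Lyapunov exponent is less than $\frac12\log\lambda$ [BFGR, BGM, BuS1, BuS2, Y]. This inequality has been verified for particular families. They include an infinite family of self-similar interval exchanges [BuS2] and many two-letter substitutions [RS, S3]. The general two-letter case is stated as open in [S3].

The known examples with a Lebesgue component generalize Rudin–Shapiro [Fr, CGS, FM] and have $\lambda\in\mathbb Z$. Questions (i) and (ii) of [BeS, §6.1] ask whether bijective substitutions are always singular, and whether a Lebesgue component can occur with $\lambda\notin\mathbb Z$.

### New results

Let $M_n$ be the Fourier matrix of $\zeta^n$. Its entry $(a,b)$ is $\sum x^y$, summed over the positions $y$ of $b$ in $\zeta^n(a)$. Positions lie in a free abelian group $\Gamma$, and $\zeta$ induces an endomorphism $\sigma$ of the Laurent polynomial ring $\mathbb C[\Gamma]$. Section 2 gives the precise definitions and normalizations, including the modules $V$ and $V^-$ used below.

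**Theorem A.** *For a system of type (W) or (T), the following are equivalent.*

1. *The maximal spectral type has a nonzero absolutely continuous part.*
2. $\inf_n\lambda^{-n/2}\int_{\widehat\Gamma}\|M_n\|>0$.
3. *There are composition factors $F$ of $V$ and $F'$ of $V^-$, and a perfect bilinear pairing between them, such that $\langle\varphi u,\varphi u'\rangle=\lambda\,\sigma\langle u,u'\rangle$.*
4. *There are matrices $P,P'$ over $\mathbb C[\Gamma]$ and nonzero $a,b\in\mathbb C[\Gamma]$ such that*
$$\operatorname{tr}\big(M_n^*\,\sigma^n(P)\,M_nP'\big)=\lambda^n\sigma^n(a)\,b\qquad\text{for all }n\ge0 .$$

Condition 4 generalizes the identity $|P_n|^2+|Q_n|^2=2^{n+1}$ for the Rudin–Shapiro polynomials.

**Theorem B.** *Every bijective block substitution on $\mathbb Z^m$ has purely singular spectrum. It suffices that the letter at the corner $0$ of $\zeta(a)$ depends bijectively on $a$. Likewise, if the words $\zeta(a)$ of a substitution of arbitrary lengths begin with distinct letters, then its subshift and its self-similar flow have purely singular spectrum.*

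**Theorem C.** *If there is an absolutely continuous component, then $L$ has at least $2\deg\lambda$ nonzero eigenvalues, counted with multiplicity. For a word substitution or its self-similar flow, it has at least $2\deg\lambda+1$. In particular, the spectrum is purely singular if $L$ has irreducible characteristic polynomial, and for every word substitution on two letters.*

Rudin–Shapiro, with nonzero eigenvalues $2,\pm\sqrt2$, attains the second bound.

**Theorem D.** *Every self-similar (periodic type) interval exchange has purely singular spectrum. So does the translation flow along either invariant foliation of any pseudo-Anosov map with orientable foliations.*

**Theorem E.** *There are primitive substitutions with $\lambda=2+\sqrt2$ and with $\lambda=4+2\sqrt2$ whose subshifts and self-similar flows have a Lebesgue component. In the second case the flow is weakly mixing.*

Theorems B and E answer Questions (i) and (ii) of [BeS]. We do not settle their Question (iii), on eigenvalues of modulus $\sqrt\lambda$ for non-constant length.

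The main new step is in §4. We form two matrix Riesz products, one forward and one backward in the substitution hierarchy. Their Fourier supports are transverse, and their product is an invariant function. A counting argument then replaces one of them by a polynomial.

## 2. Setting

### Positions

In case (T) there are prototiles $T_a\subset\mathbb R^m$, each compact and the closure of its interior, and an expanding linear map $Q$. They satisfy $QT_a=\bigcup_b(T_b+D_{ab})$, with disjoint interiors. The tile $T_b+y$ has *position* $y$.

We translate the prototiles so that each $\zeta(a)$ contains a tile at position $0$. To do so, choose $\delta_a\in D_{a,b(a)}$, solve $Qc_a=c_{b(a)}+\delta_a$, and replace $T_a$ by $T_a-c_a$. For intervals and blocks we use left endpoints and lower corners.

Let $\Gamma\subset\mathbb R^m$ be generated by the differences of positions within the patches $\zeta^n(a)$. It is finitely generated by finite local complexity. By our normalization, it contains the sets $D_{ab}$ and satisfies $Q\Gamma\subset\Gamma$. Put $S=Q|_\Gamma$, let $\pi:\Gamma\to\mathbb R^m$ be the inclusion, and put $\pi_k=Q^k\pi$.

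In case (W), first replace $\zeta$ by a power so that no ratio of distinct nonzero eigenvalues of $L$ is a root of unity. Let $S$ be the abelianization of $\zeta$, acting on $\mathbb Z^d$, and let $\pi_k(\gamma)$ be the sum of the coordinates of $S^k\gamma$. Put
$$\Gamma=\mathbb Z^d/\{\gamma:\pi_k(\gamma)=0\text{ for all }k\ge d\}.$$
This group is free abelian. The map $S$ is injective on it, because $S$ is invertible on $S^d\mathbb Q^d$. The *position* of a letter in a word is the class in $\Gamma$ of the prefix before it. Let $D_{ab}$ be the set of positions of $b$ in $\zeta(a)$. Put $m=1$, $Q=\lambda$ and $\pi=\lim\lambda^{-k}\pi_k$. The homomorphism $\pi$ is positive on each letter, so distinct prefixes of a word have distinct classes.

In both cases $\pi S=Q\pi$. Let $\Delta\subset\Gamma$ be the set of differences of two positions in a common $\zeta^n(a)$. Then
$$\{\gamma\in\Delta:|\pi\gamma|\le s\}\text{ is finite for every }s.\tag{1}$$

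### Fourier matrices

Put $\Gamma_\infty=\bigcup_nS^{-n}\Gamma\subset\Gamma\otimes\mathbb Q$. Let $R=\mathbb C[\Gamma_\infty]$, with monomials $x^\gamma$, and let $K$ be its fraction field. The rules $\sigma x^\gamma=x^{S\gamma}$ and $(x^\gamma)^-=x^{-\gamma}$ define commuting $\mathbb C$-linear automorphisms of $K$.

Let $X$ be the compact dual group of $\Gamma_\infty$, with Haar measure. Nonzero elements of $R$ are almost everywhere nonzero on $X$, so $K$ is a field of measurable functions. The map $\sigma$ is induced by an automorphism of $X$. Hence it also acts on measurable functions and on measures, and it respects Lebesgue decomposition.

Define
$$M_{ab}=\sum_{\delta\in D_{ab}}x^\delta,\qquad M_n=\sigma^{n-1}(M)\cdots\sigma(M)M,\qquad A_n=\lambda^{-n/2}M_n,\qquad A=A_1 .$$
Then $M_n$ is the Fourier matrix of $\zeta^n$, so
$$\text{each entry of }M_n\text{ has }O(\lambda^n)\text{ terms, all with coefficient }1.\tag{2}$$
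We use the Hilbert–Schmidt norm, and $^*$ is the pointwise adjoint. The letters $c,C$ denote positive constants.

### Modules

A *module* is a finite-dimensional $K$-space with an additive map $\varphi$ satisfying $\varphi(fv)=\sigma(f)\varphi(v)$. It is *invertible* if $\varphi$ is bijective. On a simple module, $\varphi$ is zero or bijective.

In row coordinates, $\varphi v=\sigma(v)N$ for a matrix $N$, and $\varphi^n$ has matrix $N_n=\sigma^{n-1}(N)\cdots N$. A change of basis replaces $N$ by $\sigma(B)NB^{-1}$.

If $F$ has matrix $N$ and $\mu\in\mathbb C^\times$, then $F(\mu)$ and $F^-$ are the modules with matrices $\mu N$ and $N^-$. If $F$ is invertible, its dual $F^\vee$ has matrix $(N^T)^{-1}$. The one-dimensional module with matrix $\mu$ is $K(\mu)$.

Finally, $V$ is the module with matrix $M$. We identify $V^-\otimes V$ with $\operatorname{Mat}_d(K)$, on which $\varphi(P)=M^*\sigma(P)M$.

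We use the following standard theorem.

**Chevalley's theorem.** *The tensor product of two simple invertible modules is semisimple.*

Indeed, invertible modules form a Tannakian category over the fixed field $K^\sigma$, which has characteristic zero. The subcategory generated by finitely many objects becomes the representation category of an algebraic group after a finite extension of scalars [De, §6]. Such an extension preserves and reflects semisimplicity. For representations in characteristic zero the statement is in [Ch].

## 3. From the spectrum to the torus

This section adapts the Riesz product and equidistribution methods of [Q, BGM, BuS1, BuS2, Y]. The use of $L^1$ norms follows Bourgain [Bo].

Let $\omega$ range over $\mathbb R/\mathbb Z$ in case (W) and over $\mathbb R^m$ in case (T). For $k\ge d$, let $j_k(\omega)\in\widehat\Gamma$ be the character $\gamma\mapsto e(\omega\cdot\pi_k\gamma)$, where $e(t)=e^{2\pi it}$. Write $f[k]=f\circ j_k$, so that $(\sigma f)[k]=f[k+1]$.

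In case (W), let $\rho$ be Lebesgue measure. In case (T), let $\rho$ be a probability measure with a Fejér density whose Fourier transform has sufficiently small support. In both cases $\rho$ is equivalent to Lebesgue measure. Positions of tiles of the same type are uniformly separated, so orthogonality and (2) give
$$\int\|A_n[k]\|^2d\rho=\int_X\|A_n\|^2\le C.\tag{3}$$
Moreover,
$$(j_k)_*\rho\ \text{ converges weakly to Haar measure on }\widehat\Gamma.\tag{4}$$
To see this, fix $\gamma\ne0$. In case (T), $|\pi_k\gamma|\to\infty$. In case (W), $\pi_k\gamma$ is a nondegenerate integer linear recurrence that is not eventually zero. It therefore has finitely many zeros, by the Skolem–Mahler–Lech theorem. In both cases $\widehat\rho(\pi_k\gamma)=0$ for large $k$.

**Lemma 1.** *Let $U$ be the diagonal matrix of densities of the tile types. For $k\ge d$, the vague limit*
$$\Sigma_k=\lim_n A_n[k]^*\,U\,A_n[k]\,d\omega$$
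*exists. The maximal spectral type is, up to reflection, the supremum of the types of the measures $\operatorname{tr}\Sigma_k$.*

*Proof.* We use three standard facts [Q, Mo, S1, S2]. Each point of the system decomposes uniquely into supertiles of level $k$. Those of type $b$ have density $\lambda^{-k}U_{bb}$. The proportion of a supertile within a fixed distance of its boundary tends to zero as its level grows.

Let $\Lambda_b$ be the set of locations, in $\mathbb Z$ or $\mathbb R^m$, of the level-$k$ supertiles of type $b$. Let $\eta_{bc}$ be the pair correlation measure of $\Lambda_b$ and $\Lambda_c$. Counting only pairs that lie in a common supertile of level $k+n$ gives a finite measure. Its Fourier transform is $\lambda^{-k}(A_n[k]^*UA_n[k])_{bc}$.

As $n\to\infty$, these finite measures increase to the translation bounded measure $\eta_{bc}$. Their transforms therefore converge as distributions. By positivity of the matrices, they converge vaguely.

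For bounded, compactly supported $g_b$, the function $\sum_b\sum_{y\in\Lambda_b}g_b(-y)$ has spectral measure $\lambda^{-k}\widehat g^{\,*}\Sigma_k\widehat g$, up to the sign convention. Any bounded function of the patch near the origin agrees with such a function outside a set whose measure tends to zero as $k\to\infty$. So these functions are dense in $L^2$. ∎

**Lemma 2.** *Let $\mu$ be a Radon probability measure, and let $f_n\ge0$ satisfy $\int f_n\,d\mu\le C$. If $f_n\mu$ converges vaguely to a measure singular to $\mu$, then $\int\sqrt{f_n}\,d\mu\to0$.*

*Proof.* Choose a compact set $Z$ that is null for the limit and has $\mu(Z)>1-\varepsilon$. Then $\int_Zf_n\,d\mu\to0$. Cauchy–Schwarz on $Z$ and on its complement gives $\limsup\int\sqrt{f_n}\,d\mu\le\sqrt{C\varepsilon}$. ∎

**Proof of $1\Rightarrow2$.** Let $h_k$ be the density of the absolutely continuous part of $\operatorname{tr}\Sigma_k$. By (3), $\int h_k\,d\rho\le C$. Since $\Sigma_k=A_n[k]^*\Sigma_{k+n}A_n[k]$, we have
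$$h_k\le\|A_l[k]\|^2\,\|A_n[k+l]\|^2\,h_{k+l+n}.$$
Take fourth roots and apply Hölder's inequality with exponents $4,2,4$:
$$\int h_k^{1/4}d\rho\le C\Big(\int\|A_n[k+l]\|\,d\rho\Big)^{1/2}.$$
By (4), the right side tends to $C(\int_X\|A_n\|)^{1/2}$ as $l\to\infty$. By Lemma 1, some $h_k$ is nonzero. This gives a positive lower bound independent of $n$. ∎

**Proof of $4\Rightarrow1$.** The identity gives $\|A_n[k]\|^2\ge c\,|a[k+n]|\,|b[k]|$. By (4), we can fix $k$ with $b[k]\not\equiv0$. Being analytic, $b[k]$ is then nonzero almost everywhere.

Also $a\neq0$ almost everywhere on $\widehat\Gamma$. So (4) gives $\varepsilon>0$ such that $\rho\{\|A_n[k]\|\ge\varepsilon\}\ge\frac12$ for all large $n$. By Lemma 2, $\operatorname{tr}\Sigma_k$ is not singular. ∎

## 4. Rigidity

Write $\Gamma\otimes\mathbb R=E^u\oplus E^{cs}$. Here $E^u$ is the sum of the generalized eigenspaces of $S$ for eigenvalues of modulus greater than one, and $E^{cs}$ is the sum of the others. Let $|\gamma|_u$ and $|\gamma|_{cs}$ be Euclidean norms of the two components of $\gamma$.

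Since $Q$ is expanding and $\pi S=Q\pi$, the linear extension of $\pi$ vanishes on $E^{cs}$. Thus $|\pi\gamma|\le C|\gamma|_u$, and $\ell:=\dim E^u\ge1$. A *slab* is a set $\{\gamma\in\Gamma_\infty:|\gamma|_u\le s\}$.

**Lemma 3.** *The set $\Delta$ meets each slab in a finite set. Moreover, for $\gamma\in\Delta$,*
$$|\gamma|_{cs}\le C\big(\log(3+|\gamma|_u)\big)^C.$$

*Proof.* The first assertion follows from (1). For the second, group the tiles into supertiles of level $l$. This gives
$$\gamma=\sum_{j<l}S^j(\delta_j-\delta_j')+S^l\gamma',\qquad \delta_j,\delta'_j\in\textstyle\bigcup D_{ab},\quad\gamma'\in\Delta .$$
If $l$ exceeds the level of the patch, we pad with zero digits and take $\gamma'=0$. It follows that $|\pi\gamma'|\le|Q^{-l}\pi\gamma|+C$.

For a suitable $l\le C\log(3+|\gamma|_u)$, this bound is independent of $\gamma$. Then $\gamma'$ lies in a fixed finite set, by (1). The powers of $S$ grow at most polynomially on $E^{cs}$, which gives the estimate. ∎

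**Proposition 4.** *Assume condition 2. Then there are an integrable matrix function $G$ on $X$, a nonzero $\kappa\in L^1(X)$, a nonzero $p\in R$, and $P\in\operatorname{Mat}_d(R)$ such that*
$$\sigma G=AGA^*,\qquad\sigma\kappa=\kappa,\qquad\operatorname{tr}(PG)=p\kappa .$$

*Proof.* We identify functions and measures on $X$ with their formal Fourier series $\sum f_\gamma x^\gamma$. "Support" means Fourier support.

**Step 1: the backward product.** Put $G_n=\sigma^{-n}(A_nA_n^*)$, so that $\sigma G_{n+1}=AG_nA^*$. By (3), a subsequence of the averages $\frac1N\sum_{n<N}G_n$ converges weakly to a positive semidefinite matrix measure $\mathcal G$. It satisfies $\sigma\mathcal G=A\mathcal GA^*$.

Let $G$ be the density of the absolutely continuous part of $\mathcal G$. Then $\sigma G=AGA^*$. By concavity and condition 2,
$$\int\Big(\frac1N\sum_{n<N}\operatorname{tr}G_n\Big)^{1/2}\ge\frac1N\sum_{n<N}\int\|A_n\|\ge c.$$
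Lemma 2 now gives $\int\operatorname{tr}G>0$.

**Step 2: $G$ is supported in a slab.** The frequencies of $G_n$ have the form $\sum_{j=1}^nS^{-j}(\delta_j-\delta'_j)$. Hence all $G_n$, and also $\mathcal G$, are supported in one slab $|\gamma|_u\le w-1$.

For $t\in E^u$, let $\theta_t$ be the translation of $X$ that multiplies $x^\gamma$ by $e(t\cdot\gamma_u)$. Choose a Schwartz function $g$ on $E^u$ whose Fourier transform equals $1$ on the ball of radius $w-1$ and vanishes outside the ball of radius $w$. Comparing coefficients gives
$$\mathcal G=\int g(t)\,\theta_t\mathcal G\,dt .$$
This implies $\|\theta_t\mathcal G-\mathcal G\|\le\|g(\cdot-t)-g\|_1\|\mathcal G\|$ in total variation. So $t\mapsto\theta_t\mathcal G$ is norm continuous, and the integral is a Bochner integral.

Taking the absolutely continuous part is a bounded linear operator that commutes with translations. Therefore $G=\int g(t)\,\theta_tG\,dt$, and $G$ is supported in $|\gamma|_u\le w$.

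**Step 3: the forward product.** The matrices $H_n=A_n^*A_n$ are supported in $\Delta$ and have uniformly bounded coefficients. They satisfy $H_{n+1}=A^*\sigma(H_n)A$. Let $H$ be a coefficientwise limit of a subsequence of their Cesàro averages. It is a formal series supported in $\Delta$, and $H=A^*\sigma(H)A$.

A series with finitely many terms in each slab can be multiplied by a series supported in a slab, because each coefficient of the product is a finite sum. This product is $R$-bilinear and commutes with $\sigma$. So we may define $\kappa=\operatorname{tr}(HG)$, and
$$\sigma\kappa=\operatorname{tr}\big(\sigma(H)AGA^*\big)=\kappa .$$
For every $n$,
$$\int\operatorname{tr}(H_nG)=\int\operatorname{tr}(A_nGA_n^*)=\int\operatorname{tr}\sigma^nG=\int\operatorname{tr}G.$$
Only a fixed finite set of coefficients of $H_n$ enters the left side. Passing to the limit gives $\kappa_0=\int\operatorname{tr}G>0$.

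**Step 4: $\kappa$ is integrable and supported in $\{\gamma_u=0\}$.** Suppose $\gamma_u\ne0$. The points $S^{-n}\gamma$, $n\ge0$, are distinct and stay in one slab. Hence there is a finite set $\Delta'\subset\Delta$, independent of $n$, such that
$$\kappa_\gamma=\kappa_{S^{-n}\gamma}=\sum_{\alpha\in\Delta'}\operatorname{tr}\big(H_\alpha G_{S^{-n}\gamma-\alpha}\big).$$
The right side tends to zero by the Riemann–Lebesgue lemma. So $\kappa_\gamma=0$.

Let $H^0$ be the polynomial obtained by restricting $H$ to $|\gamma|_u\le w$. On the subgroup $\{\gamma_u=0\}$, the coefficients of $\kappa$ agree with those of $\operatorname{tr}(H^0G)\in L^1$. Thus $\kappa$ is a conditional expectation of $\operatorname{tr}(H^0G)$, and is integrable.

**Step 5: cutting $H$.** For large $s$, we look for a polynomial $p$ supported in
$$\{\gamma\in\Gamma:|\gamma|_u\le s,\ |\gamma|_{cs}\le C_0\}$$
such that all coefficients of $pH$ vanish in the shell $s+w<|\gamma|_u\le s+3w$.

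The group $\Gamma$ is a lattice in $E^u\oplus E^{cs}$. So, for a large fixed $C_0$, there are at least $cs^\ell$ unknown coefficients. By Lemma 3, every frequency in the shell that can occur in $pH$ satisfies $|\gamma|_{cs}\le C(\log s)^C$. The number of homogeneous linear conditions is therefore $O(s^{\ell-1}(\log s)^C)$. For large $s$ there is a solution $p\neq0$.

Write $pH=P+P_\infty$, where $P$ is supported in $|\gamma|_u\le s+w$ and $P_\infty$ in $|\gamma|_u>s+3w$. By Lemma 3, $P$ is a polynomial. In the identity
$$p\kappa=\operatorname{tr}(PG)+\operatorname{tr}(P_\infty G),$$
both $p\kappa$ and $\operatorname{tr}(PG)$ are supported in $|\gamma|_u\le s+2w$. The last term is supported outside that slab. It must therefore vanish. ∎

**Proof of $2\Rightarrow3$.** Define a $K$-linear map $\Theta$ from $V^-\otimes V=\operatorname{Mat}_d(K)$ to measurable functions by $\Theta(Z)=\operatorname{tr}(ZG)$. The equation for $G$ gives $\Theta(\varphi Z)=\lambda\,\sigma(\Theta Z)$.

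By Proposition 4, the image of $\Theta$ contains the nonzero invariant function $\kappa$. Hence
$$\Theta^{-1}(K\kappa)/\ker\Theta\cong K(\lambda).$$
So $K(\lambda)$ is a composition factor of $F'\otimes F$, for some composition factors $F'$ of $V^-$ and $F$ of $V$. The map $\varphi$ is nonzero on both, so both are invertible.

By Chevalley's theorem, $K(\lambda)$ is a quotient of $F'\otimes F$. The resulting pairing is nonzero, and its two kernels are submodules. By simplicity it is perfect. ∎

**Proof of $3\Rightarrow4$.** There is a submodule $Z\subset\operatorname{Mat}_d(K)$ with a surjection $\xi:Z\to K(\lambda)$. Choose $P_0\in Z$ with $\xi(P_0)=1$. Extend $\xi$ to a linear functional $\operatorname{tr}(\,\cdot\,P_0')$ on $\operatorname{Mat}_d(K)$. Choose nonzero $a,b\in R$ so that $P=aP_0$ and $P'=bP'_0$ have entries in $R$. Then
$$\operatorname{tr}(\varphi^n(P)P')=\lambda^n\sigma^n(a)b,$$
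which is the required identity over $R$.

For large $j$, replacing $P,a$ by $\varphi^jP,\lambda^j\sigma^ja$ puts them over $\mathbb C[\Gamma]$. Multiply $P'$ and $b$ by a monomial so that $b$ has a nonzero constant term. Then discard their terms with exponents outside $\Gamma$. This last operation is $\mathbb C[\Gamma]$-linear, so the identity is preserved. ∎

This completes the proof of Theorem A.

## 5. Constraints on composition factors

The applications combine condition 3 with the fact that $M_n$ has only the coefficients $0$ and $1$.

**Lemma 5.** *Let $N$ be the matrix of a subquotient of $V$ or $V^-$. There are nonzero $a,b\in R$ with the following property. Each entry of $\sigma^n(a)\,b\,N_n$ lies in $R$, has $O(\lambda^n)$ terms, and has coefficients in a finite set independent of $n$. The property persists if $a,b$ are replaced by nonzero multiples.*

*Proof.* We treat a subquotient $V_1/V_0$ of $V$; the other case is the same. Lift its basis to the rows of a matrix $\Phi$. Extend the coordinate map on $V_1$ to a linear map $v\mapsto v\Psi$ on $V$. Then $N_n=\sigma^n(\Phi)M_n\Psi$.

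Let $a$ and $b$ clear the denominators of $\Phi$ and $\Psi$. By (2), each coefficient in $\sigma^n(a\Phi)M_n(b\Psi)$ is a subsum of one fixed finite list, namely the products of a coefficient of $a\Phi$ with a coefficient of $b\Psi$. The bound on the number of terms also follows from (2). ∎

**Lemma 6.** *If $Z\neq0$ is invertible, and both $Z$ and $Z(\mu)$ are subquotients of $V^-$, then $|\mu|=1$.*

*Proof.* Choose $a,b$ as in Lemma 5 for both modules. The nonzero matrices $\sigma^n(a)bN_n$ and $\mu^n\sigma^n(a)bN_n$ have all their coefficients in a fixed finite set. So $\mu^n$ takes only finitely many values. ∎

For the rest of this section and in §6, suppose that condition 3 holds. Put $r=\dim F$. Let $N,N'$ be matrices of $F,F'$, and let $J$ be the matrix of the pairing. Then $F'\cong F^\vee(\lambda)$ and $N_nJN_n'^{\,T}=\lambda^n\sigma^n(J)$. Hence
$$\det N_n\,\det N'_n=\lambda^{rn}\,\sigma^n(\det J)/\det J.\tag{5}$$

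Fix any translation invariant total order on $\Gamma_\infty$. Let $\operatorname{lc}(f)$ be the coefficient of the least monomial of $f\in R\setminus\{0\}$. It extends multiplicatively to $K^\times$. For fixed $f\in K^\times$, the numbers $\operatorname{lc}(\sigma^nf)$ lie in a finite subset of $\mathbb C^\times$.

**Lemma 7.** *We have $c\lambda^n\le|\operatorname{lc}(\det N_n)|\le C\lambda^{(r-1)n}$. In particular $r\ge2$.*

*Proof.* A product of $r$ polynomials, each with bounded coefficients and $O(\lambda^n)$ terms, has coefficients $O(\lambda^{(r-1)n})$. So Lemma 5 gives the upper bound, for both $N_n$ and $N'_n$. The upper bound for $N_n'$ and (5) give the lower bound for $N_n$. ∎

**Lemma 8.** *Let $\mathcal O$ be a valuation ring of $K$ with $\sigma\mathcal O=\mathcal O$ that contains the entries of $M$. There is $B\in GL_d(\mathcal O)$ such that $\sigma(B)MB^{-1}$ is block triangular, with diagonal blocks representing the composition factors of $V$. The same holds for $M^-$ and $V^-$.*

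*Proof.* Refine a composition series to a full flag of subspaces. Divide a generator of the first line by a coordinate of least valuation. The resulting vector belongs to a basis of $\mathcal O^d$. Pass to the quotient and continue by induction. ∎

## 6. Singular spectrum

### Proof of Theorem B

Pass to a power of $\zeta$ for which the corner or first-letter permutation is the identity. Suppose there is an absolutely continuous component, and take $F,F'$ from Theorem A.

Order $\mathbb R^m$ lexicographically. The positive diagonal map $Q$ preserves this order. Consider the valuation
$$\nu(f)=\min\{\pi\gamma:f_\gamma\ne0\}\qquad(f\in R\setminus\{0\}).$$
Its ring $\mathcal O$ and maximal ideal $\mathfrak m$ are $\sigma$-invariant. All positions other than the corner have $\pi\gamma>0$. Hence $M\equiv I\pmod{\mathfrak m}$.

Take $N$ to be the block representing $F$ in Lemma 8. Over the residue field, the module with matrix $I$ is a direct sum of trivial one-dimensional modules. So are all its subquotients, including the reduction of $N$. Thus $\det N\equiv\sigma(g)/g$ for some $g\in\mathcal O^\times$, and
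$$\det N_n\in\frac{\sigma^ng}{g}\,(1+\mathfrak m).$$

Choose a total order on $\Gamma_\infty$ that refines the order given by $\pi$. Then $\operatorname{lc}=1$ on $1+\mathfrak m$. Therefore $\operatorname{lc}(\det N_n)=\operatorname{lc}(\sigma^ng)/\operatorname{lc}(g)$ is bounded, contradicting Lemma 7. ∎

Theorem B also covers the non-primitive aperiodic bijective substitutions of [B]. For them $L/\lambda$ is doubly stochastic, so a power of $\zeta$ is a disjoint union of primitive bijective substitutions.

### Proof of Theorem C

An automorphism $\tau$ of $\mathbb C$ acts on $K$ through coefficients. It commutes with $\sigma$ and fixes $M$. So the modules $F^\tau,F'^\tau$ with matrices $\tau N,\tau N'$ are composition factors of $V,V^-$, and $F'^\tau\cong(F^\tau)^\vee(\tau\lambda)$.

If $F^\tau\cong F$, then $F'^\tau\cong F'(\tau\lambda/\lambda)$. Lemma 6 gives $|\tau\lambda|=\lambda$, and the Perron–Frobenius theorem gives $\tau\lambda=\lambda$. Hence there are at least $\deg\lambda$ non-isomorphic factors $F^\tau$. Each has dimension $r\ge2$.

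For a word substitution or its flow, let $[a]\in\Gamma$ be the class or the length of the letter $a$. Telescoping gives
$$\sum_bM_{ab}(x^{[b]}-1)=x^{S[a]}-1,$$
as observed in [RS, S3]. So $V$ has the additional one-dimensional factor $K(1)$.

It remains to show that these factors account for *nonzero* eigenvalues of $L$. For $f\in R$, let $\nu(f)$ be the order of vanishing at $t=0$ of $\sum f_\gamma e^{t(\gamma)}$, where $t\in\operatorname{Hom}(\Gamma\otimes\mathbb Q,\mathbb C)$. This is a valuation with $\nu\circ\sigma=\nu$. Both $M$ and $M^-$ reduce to $L$ over its residue field.

The valuation of the determinant of a module does not depend on the basis. By Lemma 8, it is nonnegative for each factor of $V$ or $V^-$. Applying $\tau$ to (5) then shows that it is zero for every $F^\tau$. It is also zero for $K(1)$.

The corresponding diagonal blocks of $\sigma^n(B)M_nB^{-1}$ therefore stay invertible over the residue field. So for all $n$ we have $\operatorname{rank}L^n\ge r\deg\lambda$, with an additional $1$ in the word case. For large $n$, this rank is the number of nonzero eigenvalues. ∎

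### Proof of Theorem D

We prove a more general statement.

**Proposition 9.** *Suppose the free group on the alphabet is identified with $\pi_1(Y,y)$, where $Y$ is a compact oriented surface with boundary. Suppose that $\zeta$ is induced by an orientation preserving homeomorphism $f$ of $Y$ fixing $y$. Then the subshift and the self-similar flow of $\zeta$ have purely singular spectrum.*

The proof uses the twisted intersection form. An explicit version of this form for interval exchanges is constructed in [RS].

*Proof.* Pass to a power so that $f$ preserves each boundary circle. In both cases $\Gamma$ is a quotient of $H_1(Y;\mathbb Z)$ on which $S$ is an automorphism. Let $\widetilde Y$ be the corresponding cover, with deck group $\Gamma$. Let $\widetilde f$ be the lift of $f$ that fixes a chosen lift of $y$.

The lifts of the generators form an $R$-basis of the first homology of $\widetilde Y$ relative to the fibre over $y$, with complex coefficients. In this basis $\widetilde f$ acts $\sigma$-semilinearly with matrix $M$. Hence
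$$W=H_1(\widetilde Y;\mathbb C)\otimes_RK$$
is an invertible submodule of $V$ of codimension one.

The equivariant intersection form $(z,z')=\sum_\gamma(z\cdot\gamma z')\,x^\gamma$ is bilinear on $W\times W^-$. Since $\widetilde f$ preserves intersection numbers,
$$(\varphi z,\varphi z')=\sigma(z,z').$$
By Poincaré–Lefschetz duality for covers [Mi], the radical $W_0$ of this form is the image of $H_1(\partial\widetilde Y;\mathbb C)\otimes_RK$. Each boundary circle of $Y$ contributes an invariant subspace of dimension at most one. So all composition factors of $W_0$ are one-dimensional, and
$$(W/W_0)^-\cong(W/W_0)^\vee .$$

Suppose there is an absolutely continuous component, and take $F,F'$ from Theorem A. By Lemma 7, $\dim F\ge2$, so $F$ is a factor of $W/W_0$. Hence $F^\vee$ is a factor of $V^-$. But $F'\cong F^\vee(\lambda)$ is also a factor of $V^-$. Lemma 6 gives $\lambda=1$, a contradiction. ∎

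To deduce Theorem D, we recall Veech's construction [Ve, §8]. Take an exchange of intervals $I_a\subset I$ whose Rauzy–Veech induction is periodic. After a suitable number of periods, the induced map on a subinterval $I'$ is a scaled copy of the original, with the same labels. Let $\zeta(a)$ be the itinerary of $I'_a$ until it returns to $I'$. Then $\zeta$ is primitive and aperiodic, and its subshift is measurably isomorphic to the exchange.

The exchange is the return map to $I$ of the vertical flow on a translation surface. This surface has an affine automorphism $f$ with derivative $\operatorname{diag}(\lambda^{-1},\lambda)$ that sends each $I_a$ to $I'_a$. The vertical flow is the self-similar flow of $\zeta$. Conversely, every pseudo-Anosov map with orientable foliations has a power that arises in this way.

Blow up the singular and marked points to boundary circles. The resulting surface is homotopy equivalent to $I$ with one vertical return arc attached for each $I_a$. The map $f$ sends the arc $a$ to a path reading $\zeta(a)$. After an isotopy that fixes a base point in $I$, Proposition 9 applies. For the other foliation, use $f^{-1}$. ∎

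## 7. Lebesgue spectrum with irrational expansion

We now prove Theorem E. On the 32 letters $a_g$, with $a\in\{1,2,3,4\}$ and $g\in\mathbb Z/8$, define
$$\begin{aligned}
1_g&\mapsto 1_{g+4}\,2_{g+1}\,3_{g+7}\,4_{g+6}, &\qquad 2_g&\mapsto 1_g\,2_g\,3_g,\\
4_g&\mapsto 1_{g+4}\,2_{g+7}\,3_{g+1}\,4_{g+2}, & 3_g&\mapsto 2_g\,3_{g+4}\,4_g .
\end{aligned}$$
In the substitution graph, every letter leads to some $2_g$ and is reached from some $2_g$. There is a loop at $2_g$ and a path $2_g\to1_g\to2_{g+1}$. So the substitution is primitive.

The lengths $(\sqrt2,1,1,\sqrt2)$, independent of $g$, form a positive eigenvector with eigenvalue $\lambda=2+\sqrt2$. Since $\lambda$ is irrational, the substitution is aperiodic.

Put $z=e^{i\pi/4}$, and record a shift of the subscript by $h$ as $z^h$. This gives the matrix $B$ below:
$$B=\begin{pmatrix}-1&z&\bar z&-i\\1&1&1&0\\0&1&-1&1\\-1&\bar z&z&i\end{pmatrix},\qquad W=\operatorname{diag}(\sqrt2,1,1,\sqrt2).$$
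Using $z+\bar z=\sqrt2$ and $z-\bar z=i\sqrt2$, direct multiplication gives $BWB^*=\lambda W$.

Positions depend only on the letters without their subscripts. We may therefore compute them in the free abelian group on $1,2,3,4$, which maps onto $\Gamma$ in both cases (W) and (T). Put
$$(N_n)_{ab}=\sum_hz^h(M_n)_{a_0,b_h}.$$
Then $N_n=\sigma^{n-1}(N_1)\cdots N_1$.

Without subscripts, each substituted word is a block of consecutive letters of $1234$. Let $p_b$ be the position of $b$ in $1234$, and let $q_a$ be the position where the block for $a$ starts. Then
$$N_1=\operatorname{diag}(x^{-q_a})\,B\,\operatorname{diag}(x^{p_b}).$$
The diagonal factors are unitary and commute with $W$. Hence $N_nWN_n^*=\lambda^nW$, and so $\|A_n\|\ge c$ everywhere, for all $n$. The same bound holds for any power of the substitution. Lemma 1 gives $\operatorname{tr}\Sigma_k\ge c\,d\omega$, for both the subshift and the flow. Thus both have a Lebesgue component.

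For the second example, apply the same construction to
$$B\otimes\begin{pmatrix}1&1\\1&-1\end{pmatrix}\quad\text{and}\quad W\otimes I_2,$$
with indices in lexicographic order. The nonzero entries are again eighth roots of unity, and they occupy consecutive places in each row. The new substitution graph contains a copy of the old one, and every letter leads to that copy and is reached from it.

We obtain a primitive aperiodic substitution on 64 letters, with $\lambda=4+2\sqrt2$ and a Lebesgue component. Since $4-2\sqrt2>1$, this $\lambda$ is not a Pisot number. A self-similar flow on the line with non-Pisot expansion is weakly mixing [S1]. ∎

## References

[B] A. Bartlett, Spectral theory of $\mathbb Z^d$ substitutions, *Ergodic Theory Dynam. Systems* 38 (2018), 1289–1341.

[BeS] A. Berlinkov, B. Solomyak, Singular substitutions of constant length, *Ergodic Theory Dynam. Systems* 39 (2019), 2384–2402.

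[BFGR] M. Baake, N. P. Frank, U. Grimm, E. A. Robinson, Geometric properties of a binary non-Pisot inflation and absence of absolutely continuous diffraction, *Studia Math.* 247 (2019), 109–154.

[BG] M. Baake, U. Grimm, Squirals and beyond: substitution tilings with singular continuous spectrum, *Ergodic Theory Dynam. Systems* 34 (2014), 1077–1102.

[BGM] M. Baake, F. Gähler, N. Mañibo, Renormalisation of pair correlation measures for primitive inflation rules and absence of absolutely continuous diffraction, arXiv:1805.09650.

[Bo] J. Bourgain, On the spectral type of Ornstein's class one transformations, *Israel J. Math.* 84 (1993), 53–63.

[BuS1] A. Bufetov, B. Solomyak, A spectral cocycle for substitution systems and translation flows, arXiv:1802.04783.

[BuS2] A. Bufetov, B. Solomyak, On substitution automorphisms with pure singular spectrum, arXiv:2003.11287.

[CGS] L. Chan, U. Grimm, I. Short, Substitution-based structures with absolutely continuous spectrum, arXiv:1706.05289.

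[Ch] C. Chevalley, *Théorie des groupes de Lie, Tome III*, Hermann, 1955.

[De] P. Deligne, Catégories tannakiennes, in *The Grothendieck Festschrift II*, Birkhäuser, 1990, 111–195.

[FM] N. P. Frank, N. Mañibo, Spectral theory of spin substitutions, arXiv:2108.08642.

[Fr] N. P. Frank, Substitution sequences in $\mathbb Z^d$ with a non-simple Lebesgue component in the spectrum, *Ergodic Theory Dynam. Systems* 23 (2003), 519–532.

[Mi] J. Milnor, A duality theorem for Reidemeister torsion, *Ann. of Math.* 76 (1962), 137–147.

[Mo] B. Mossé, Reconnaissabilité des substitutions et complexité des suites automatiques, *Bull. Soc. Math. France* 124 (1996), 329–346.

[Q] M. Queffélec, *Substitution Dynamical Systems: Spectral Analysis*, 2nd ed., Springer, 2010.

[RS] H. Rajabzadeh, P. Safaee, Twisted cocycle for interval exchange transformations: invariant structures and Lyapunov spectrum, arXiv:2501.16824.

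[S1] B. Solomyak, Dynamics of self-similar tilings, *Ergodic Theory Dynam. Systems* 17 (1997), 695–738.

[S2] B. Solomyak, Nonperiodicity implies unique composition for self-similar translationally finite tilings, *Discrete Comput. Geom.* 20 (1998), 265–279.

[S3] B. Solomyak, On the Lyapunov spectrum of the twisted cocycle for substitutions, arXiv:2502.14308.

[Ve] W. A. Veech, Gauss measures for transformations on the space of interval exchange maps, *Ann. of Math.* 115 (1982), 201–242.

[Y] R. Yaari, Uniformly distributed orbits in $\mathbb T^d$ and singular substitution dynamical systems, arXiv:2108.13882.
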